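\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\G{{\mathcal G}}
\def\Y{{\mathcal Y}}
\def\T{{\mathcal T}}
\def\cR{{\mathcal R}}
\def\cN{{\mathcal N}}
\def\cB{{\mathcal B}}
\def\cF{{\mathcal F}}
\def\cW{{\mathcal W}}
\def\su{{\mathsf u}}
\def\sw{{\mathsf w}}
\def\1{{\mathbf 1}}
\def\Ei{E_{\rm int}}
\def\les{\lesssim}
\def\lea{\lessapprox}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Escape of mass from a harmonic trap]{On the escape of the whole mass for the 2D nonlinear Schr\"odinger equation with harmonic potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the two-dimensional nonlinear Schr\"odinger equation with a harmonic potential, finite energy solutions are confined and ground states are orbitally stable. We show that both properties fail when only the mass is controlled. For the defocusing cubic equation and Baire generic data in $L^2$, the whole mass escapes to infinity along a sequence of times, in space and in frequency, at a polynomial rate. In particular, generic orbits are not relatively compact in $L^2$, and low Sobolev norms generically have polynomial growth. For the cubic-quintic equation, the set of ground states is unstable in $L^2$. The proof shows that a fast cloud of arbitrarily small mass acts on an arbitrary solution as a prescribed external field, for long enough to displace it.
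\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the large time behavior of solutions to
\begin{equation}\label{NLS}
i\partial_t\psi=H\psi+F(\psi),\qquad H=-\Delta+|x|^2,\quad (t,x)\in\R\times\R^2,
\end{equation}
where $F(z)=\kappa_1|z|^2z+\kappa_2|z|^4z$. We treat the \emph{cubic} (Gross--Pitaevskii) case $(\kappa_1,\kappa_2)=(1,0)$ and the \emph{cubic-quintic} case $(\kappa_1,\kappa_2)=(-\mu,1)$, $\mu>0$. Let $\Sigma^s$ be the domain of $H^{s/2}$, with norm $\|H^{s/2}f\|_{L^2}$, and let $\Sigma=\Sigma^1$. Data in $\Sigma$, or in the Schwartz class $\mathcal S$, generate global solutions in the same space; see \cite{Caz}. These solutions conserve the \emph{mass} and the \emph{energy},
\[
M(\psi)=\int|\psi|^2,\qquad
E(\psi)=\|\psi\|_\Sigma^2+\int\Big(\frac{\kappa_1}2|\psi|^4+\frac{\kappa_2}3|\psi|^6\Big).
\]
In the cubic case, Dodson's theorem \cite{Dod} and the lens transform (see \cite{Tao}) extend the flow to a continuous global flow on $L^2(\R^2)$.

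Two consequences of the conservation of energy underlie the study of \eqref{NLS}. The first is \emph{confinement}: a finite energy orbit is bounded in $\Sigma$, hence relatively compact in $L^2$. The second is the \emph{orbital stability} in $\Sigma$ of ground states, which Carles and Il'yasov \cite{CI} proved for combined powers.

We ask whether these properties survive when only the mass is controlled. Physically, the question is whether an arbitrarily small fraction of the particles can move all the others. There are reasons to expect that it cannot. Every $L^2$ solution of the linear equation is periodic in time. Also, the solitons of the cubic equation on the line are orbitally stable in $L^2$ \cite{MP}. For nonintegrable equations, stability below the energy space was studied in \cite{CKSTT03}, where upper bounds on a possible instability were obtained.

Most work on the transfer to high frequencies concerns norms above the energy. For the trapped cubic equation, polynomial upper bounds are proved in \cite{PTV,SZZ}. Unbounded solutions are constructed in \cite{FR,Cha}, for the linear and the cubic oscillator, after adding a time dependent potential. On the torus $\mathbb T^2$, large finite growth was obtained in \cite{CKSTT10}, and Chen \cite{Chen} recently constructed solutions whose $H^s$ norm tends to infinity, for $s>1$. In the autonomous equations among these, the energy is finite and conserved, so only a vanishing fraction of the mass reaches high frequencies. Waves which carry all their mass to infinity were found by Schwinte and Thomann \cite{ST} for a resonant system of two lowest Landau level equations with opposite signs. To our knowledge, no solution of \eqref{NLS} was known whose orbit fails to be relatively compact in $L^2$.

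Our main result says that, generically, all the mass escapes. For $\rho>0$, set
\[
\mathcal M(\rho,f)=\int_{|x|\le\rho}|f(x)|^2dx+\int_{|\xi|\le\rho}|\hat f(\xi)|^2d\xi .
\]

\begin{theorem}\label{main}
Consider the cubic case. There exist $s_0\in(0,1)$ and $\gamma>0$ with the following property. For every $s\in[0,s_0]$, there is a dense $G_\delta$ set of data $\psi_0\in\Sigma^s$ whose solutions satisfy:
\par $(1^o)$ $\displaystyle\liminf_{T\to\infty}\frac1T\int_0^T\mathcal M(T^\gamma,\psi(t))\,dt=0$.
\par $(2^o)$ There are times $t_n\to\infty$ such that $\mathcal M(t_n^\gamma,\psi(t_n))\to0$. In particular $\psi(t_n)\rightharpoonup0$, and the orbit is not relatively compact in $L^2$.
\par $(3^o)$ Along these times, $\|\psi(t_n)\|_{H^s}\ge\frac12\|\psi_0\|_{L^2}\,t_n^{\gamma s}$.
\end{theorem}

In the cubic-quintic case, standing waves $e^{i\lambda t}Q$ are given by
\begin{equation}\label{stat}
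HQ+\lambda Q-\mu|Q|^2Q+|Q|^4Q=0 .
\end{equation}
Let $\G_\lambda$ be the set of functions $e^{i\theta}Q$, where $Q\in\Sigma$ is a positive, radial, non-increasing solution of \eqref{stat}. For the parameters considered in \cite{CI}, it contains the set of ground states which is shown there to be stable in $\Sigma$.

\begin{theorem}\label{main2}
Consider the cubic-quintic case, with $\mu>0$ and $\lambda>-2$. There exists $\varepsilon_0>0$ such that for all $Q\in\G_\lambda$ and $\delta>0$, some solution with $\psi_0\in\mathcal S$ satisfies
\[
\|\psi_0-Q\|_{\Sigma^{s_0}}<\delta,\qquad
\sup_{t\ge0}\ \inf_{\phi\in\G_\lambda}\|\psi(t)-\phi\|_{L^2}\ge\varepsilon_0 .
\]
Thus no nonempty subset of $\G_\lambda$ is orbitally stable in $\Sigma^s$, for $0\le s\le s_0$.
\end{theorem}

\begin{remark}
The exponents $s_0$ and $\gamma$ are small, and we do not know what happens for $s_0<s<1$. We obtain escape along a sequence of times, not as a full limit. In the cubic-quintic case we prove instability, but not escape.
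\end{remark}

The mechanism is the following. To a given datum, the \emph{core}, we add a \emph{cloud} of small mass, made of eigenfunctions of $H$ with eigenvalues close to $Z^2\gg1$. The cloud crosses the core once in every half period, and the interaction has size $1/Z$. On a time scale slightly longer than $Z$, the core changes the phase of the cloud but not its density. The core therefore feels a prescribed periodic force, which is exactly resonant with the oscillation of its center of mass (Kohn's theorem \cite{Kohn}). If this force is uniform, it moves the core without heating it.

The difficulty is that nothing is known about the dynamics of the core on such a time scale, so that no approximate solution is available. We follow only its mass, center and energy. To do so we separate core and cloud by a filter in time, and use the commutator identity of Constantin, E and Titi \cite{CET}. The idea of following the energy of a filtered solution comes from the $I$-method (see \cite{CKSTT03}). The passage from instability to generic behavior by Baire's theorem follows Hani \cite{Hani} and G\'erard and Grellier \cite{GG}.

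\subsection*{Notations}
We write $\|\cdot\|$ and $\langle f,g\rangle=\int f\bar g$ for the norm and scalar product of $L^2(\R^2)$. Polar coordinates are $(r,\vartheta)$, and $L=-i\partial_\vartheta$. We set
\[
U(t)=e^{-itH},\quad \T_\sigma f(t)=f(t+\sigma),\quad f_{\ge\nu}=\1_{H\ge\nu^2}f,\quad f_{<\nu}=f-f_{\ge\nu},
\]
and $f_\nu=f_{\ge\nu}-f_{\ge2\nu}$. The letter $I$ denotes a time interval of length at most one. For functions of $(t,x)\in\R\times\R^2$,
\[
\|f\|_p=\sup_I\|f\|_{L^p(I\times\R^2)},\qquad
\|f\|_\Y=\sup_t\|f(t)\|+\sup_I\|(i\partial_t-H)f\|_{L^1(I;L^2)}.
\]

\section{Symmetries and linear estimates}

For $z=x_0+i\xi_0\in\mathbb C^2$, let $\tau_zv(x)=e^{i\xi_0\cdot(x-x_0/2)}v(x-x_0)$. If $v$ solves \eqref{NLS}, so does $\tau_{e^{-2it}z}v(t)$. Define the \emph{center} and the \emph{internal energy} by
\[
P(u)=\int x|u|^2+i\im\int\bar u\nabla u,\qquad
\Ei(u)=E(u)-\frac{|P(u)|^2}{M(u)} .
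\]
Both $e^{2it}P$ and $\Ei$ are conserved. If $u=\tau_zv$ with $z=P(u)/M(u)$, then $P(v)=0$ and $E(v)=\Ei(u)$. Since $\|v\|_\Sigma^2\le E(v)+CM(v)$, the mass and internal energy of $u$ control $v$ in $\Sigma$.

The differential of $F$ is $F'(u)d=V(u)d+\tilde V(u)\bar d$, where
\[
V(u)=2\kappa_1|u|^2+3\kappa_2|u|^4,\qquad \tilde V(u)=(\kappa_1+2\kappa_2|u|^2)u^2 .
\]

Let $\Pi_\Lambda$ be the projector on the eigenspace $\{H=\Lambda\}$. By \cite{Than,KT},
\begin{equation}\label{eigen}
\|\Pi_\Lambda\|_{L^2\to L^\infty}\le C,\qquad\|\Pi_\Lambda\|_{L^2\to L^4}\le C\Lambda^{-1/12}.
\end{equation}
For $\rho,\nu\ge1$ and small $\epsilon>0$, we shall use
\begin{align}
\|f\|_4+\|f\|_{L^3(I;L^6)}&\le C\|f\|_\Y,\label{str}\\
\|f_{\ge\nu}\|_{L^4_xL^2_t(I)}&\le C\nu^{-1/6}\|f\|_\Y,\label{smooth}\\
\|f_{<\rho}\,g_{\ge\nu}\|_2&\le C_\epsilon\nu^\epsilon(\rho/\nu)^{1/2}\|f\|_\Y\|g\|_\Y.\label{bil}
\end{align}
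By Duhamel's formula and Minkowski's inequality, it is enough to know these for solutions of the linear equation. Then \eqref{str} is the Strichartz estimate, and \eqref{smooth} follows from \eqref{eigen} and Parseval's identity in time. Finally, \eqref{bil} is the dyadic sum of Poiret's bilinear estimate \cite[Theorem~2.3.13]{Poi}; see also \cite[Section~3 and Appendix]{PTV}.

The special Hermite functions are
\[
\phi_p=\frac{(a_+^*)^{p_1}(a_-^*)^{p_2}}{\sqrt{\pi\,p_1!\,p_2!}}e^{-r^2/2},\quad p\in\mathbb N^2,\qquad
a_\pm^*=\frac{e^{\pm i\vartheta}}2\Big(r-\partial_r\mp\frac ir\partial_\vartheta\Big).
\]
They form an orthonormal basis, with $H\phi_p=2(1+p_1+p_2)\phi_p$ and $L\phi_p=(p_1-p_2)\phi_p$. In particular $|L|\le H$.

\emph{From now on, $Z^2=4n_*+2$, where $n_*$ is a large integer, and $p_*=(n_*,n_*)$.} For $q\in\mathbb Z^2$, let
\[
\varrho_q(x)=\frac{\cos(\pi(q_1+q_2)/2)}{\pi^2|x|}\,e^{i(q_1-q_2)\vartheta}.
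\]
The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{hermite}
$(1^o)$ $\|\phi_p\|_{L^4}^4\le C\log(2+|p|)\,(1+p_1)^{-1/2}(1+p_2)^{-1/2}$.
\par $(2^o)$ If $|p-p_*|,|p'-p_*|\le Z^{1/10}$, then for all $\zeta\in\Sigma$,
\[
\Big|Z\int\zeta\phi_p\bar\phi_{p'}-\int\zeta\varrho_{p-p'}\Big|\le CZ^{-1/25}\|\zeta\|_\Sigma .
\]
\end{lemma}

\section{The core and the cloud}

Let $a(t,\vartheta)=\sum_{j,l\in\mathbb Z}a_{j,l}e^{-4ijt+2il\vartheta}$ be smooth and real. We associate with it the cloud and the potential
\[
w^0=\pi\sum_{|j|,|l|\le Z}(-1)^ja_{j,l}\,\phi_{p_*+(j+l,j-l)},\qquad
\Phi(t,x)=\frac{a(t,\vartheta)^2}{|x|}.
\]
Note that $\|w^0\|^2\le2\int_0^{\pi/2}\!\int_0^\pi a^2\,d\vartheta\,dt$. For a solution $\Psi\ne0$ of \eqref{NLS}, let $z=P(\Psi(0))/M(\Psi)$, and define the \emph{impulse} and the \emph{work}
\begin{align*}
\cF(\Psi)&=i\int_0^{\pi/2}e^{2it}\int\Phi\,\nabla\big(V(\Psi)\big)\,dx\,dt,\\
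\cW(\Psi)&=\int_0^{\pi/2}\!\!\int\partial_t\Phi\,V(\Psi)\,dx\,dt-2\re\big(\bar z\cdot\cF(\Psi)\big).
\end{align*}
Fix an even $\chi\in C_c^\infty(-\frac13,\frac13)$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac14,\frac14]$. Set $\psi^\flat=\chi(H/Z^2)\psi$ and $\psi^\sharp=\psi-\psi^\flat$. Both theorems rest on the following averaging result.

\begin{proposition}\label{avg}
There exist $\alpha,c>0$ such that the following holds for every $C_0\ge1$ and all large $Z$, with $A=Z^\alpha$. Let $u^0\in\mathcal S$, and assume
\[
C_0^{-1}\le M(u^0)\le C_0,\qquad\|u^0\|_{\Sigma^{22}}+\|a\|_{C^4}\le A,\qquad\|w^0\|\le1 .
\]
Let $\psi$ solve \eqref{NLS} with $\psi(0)=u^0+w^0$, and let $T\le AZ$ be such that
\begin{equation}\label{hyp}
\|\psi^\flat(t)\|_\Sigma\le A,\qquad\Ei(\psi^\flat(t))\le C_0,\qquad0\le t\le T .
\end{equation}
Denote by $\Psi_j$ the solution of \eqref{NLS} with $\Psi_j(0,x)=\psi^\flat(j\pi/2,(-1)^jx)$. Then for $t\in[0,T]$ and $n=\lfloor2t/\pi\rfloor$,
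\begin{align*}
M(\psi^\flat(t))&=M(u^0)+O(Z^{-c}),\\
e^{2it}P(\psi^\flat(t))&=P(u^0)+\frac1Z\sum_{j<n}\cF(\Psi_j)+O(Z^{-c}),\\
\Ei(\psi^\flat(t))&=\Ei(u^0)+\frac1Z\sum_{j<n}\cW(\Psi_j)+O(Z^{-c}).
\end{align*}
In particular, $\|\psi^\sharp(t)\|^2\le M(\psi)-M(\psi^\flat(t))\le\|w^0\|^2+O(Z^{-c})$.
\end{proposition}

The proof occupies the rest of this section and the next two. We set $Y=A^N$ and use two levels of losses:
\[
X\les X'\ \text{ means }\ X\le A^CX',\qquad X\lea X'\ \text{ means }\ X\le Y^CX'.
\]
The exponents $C$ and $c>0$ may change from line to line, but do not depend on $N$ or $\alpha$. We choose $N$ large, then $\alpha$ small, then $Z$ large. Thus constants, powers of $\log Z$ and the loss in \eqref{bil} (with $\epsilon=\alpha$, $\nu\le Z$) are $\les1$, and any gain $Z^{-c}$ beats any loss $Y^C$.

Let $J=[0,T]$. \emph{Outside $J$, we redefine $\psi$ by continuing it with the linear flow}, so that $(i\partial_t-H)\psi=\1_JF(\psi)$ on $\R$. Let $h=2\pi/Z^2$, and let $k$ be the real even kernel such that $\int k(\sigma)e^{-i\sigma\Lambda}d\sigma=\chi(\Lambda/Z^2)$. It decays rapidly at scale $h$. Define the core, the cloud and two kinds of increments by
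\[
u=k*_t\psi,\qquad w=\psi-u,\qquad\delta_\sigma=\T_\sigma u-u,\qquad d_\sigma=\T_\sigma\psi-u=\T_\sigma w+\delta_\sigma .
\]
Let $\cN(u,d)=F(u+d)-F(u)-F'(u)d$. Since $\int k(\sigma)d_\sigma\,d\sigma=0$,
\[
k*F(\psi)=F(u)+\cR,\qquad\cR=\int k(\sigma)\,\cN(u,d_\sigma)\,d\sigma .
\]
With the boundary term $\cB=k*(\1_JF(\psi))-\1_J\,k*F(\psi)$, we obtain
\begin{align}
(i\partial_t-H)u&=\1_J\big(F(u)+\cR\big)+\cB,\label{equ}\\
(i\partial_t-H)w&=\1_J\big(F'(u)w+\cN(u,w)-\cR\big)-\cB.\label{eqw}
\end{align}

\section{A priori estimates}

Let $\mathrm d(\Lambda)={\rm dist}(\Lambda,Z^2\mathbb Z)$. We prove that, for all $t$,
\begin{align}
\|\1_{\mathrm d(H)\ge K}\psi^\sharp(t)\|&\le YK^{-1/2},&&K\ge1,\label{B1}\\
\|\1_{|L|\ge K}\psi^\sharp(t)\|&\le YK^{-3/4},&&1\le K\le Z^{3/4},\label{B2}\\
\|H\1_{H\ge AZ^2}\psi(t)\|&\le Z^{-1},\label{B3}\\
\|\psi^\sharp\|_4&\le YZ^{-1/2}.\label{B4}
\end{align}
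These bounds hold with room to spare when $T=0$; for the last one, see \eqref{HY} below. By continuity with respect to $T$, we may assume them, and it suffices to improve each by a factor $2$.

By \eqref{eigen}, the Cauchy--Schwarz inequality, \eqref{hyp}, \eqref{B1} and \eqref{B3}, we have $\|\psi^\flat\|_\infty\les1$ and $\sum_\Lambda\|\Pi_\Lambda\psi\|\les Y$. So $\psi$ and its spectral truncations are $\les Y$ in $L^\infty$, and $\|F(\psi)\|_{\Sigma^j}\lea Z^j$ for $j=0,1,2$. Since $\psi^\flat=\int k(\sigma)U(\sigma)\psi\,d\sigma$, Duhamel's formula gives
\begin{equation}\label{conv}
\|u(t)-\psi^\flat(t)\|_{\Sigma^j}=\|w(t)-\psi^\sharp(t)\|_{\Sigma^j}\lea Z^{j-2},\qquad j=0,1,2 .
\end{equation}
By interpolation, this difference is $\lea Z^{-3/2}$ in $L^4$ and $\lea Z^{-1}$ in $L^\infty$. Hence
\begin{equation}\label{basic}
\|u(t)\|_{\Sigma\cap L^\infty}+\|F(u(t))\|_\Sigma\les1,\quad
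\|\cB\|_{L^1(\R;L^2)}\lea Z^{-2},\quad\|\cB\|_2\lea Z^{-1}.
\end{equation}

We call \emph{core factor}, and denote by $\su$, the modulus of any time translate or rotation of $u$. A \emph{cloud factor} $\sw$ is the modulus of any time translate or rotation of one of the following functions: $w$; $\Pi\psi^\sharp$, where $\Pi$ is a joint spectral projector of $(H,L)$; or $\delta_\sigma$ with $|\sigma|\le h$. Different occurrences of these symbols may denote different functions, or finite sums of them.

The function $|d_\sigma|$ is bounded by a sum of $O(1+|\sigma|/h)$ cloud factors. Powers of $1+|\sigma|/h$ disappear after integration against $k$, and we omit them in estimates involving $d_\sigma$. If $g$ is a time translation or a rotation, we have pointwise
\begin{equation}\label{point}
\begin{aligned}
|\cN(u,d_\sigma)|&\lea(\su+\sw)\sw^2,\\
|(g-1)\cN(u,d_\sigma)|&\lea(\su+\sw)\sw\,|(g-1)d_\sigma|+\sw^2|(g-1)u| .
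\end{aligned}
\end{equation}

\begin{lemma}\label{core}
We have $\|\cR\|_2\lea Z^{-1}$. For $1\le\nu\le Z$ and $|\sigma|\le1$,
\begin{gather}
\|H^{1/2}u_{<\nu}\|_\Y+\nu\|u_{\ge\nu}\|_\Y\les1+Y^C\nu/Z,\qquad
\|\delta_\sigma\|_\Y\les|\sigma|^{1/2}+Y^C/Z,\label{uY}\\
\|\su f_{\ge\nu}\|_2\les\nu^{-1/2}\|f\|_\Y .\label{uf}
\end{gather}
\end{lemma}

\begin{proof}
For $|\sigma|\le h$, Duhamel's formula gives $\|\delta_\sigma(t)\|\lea Z^{-1}$. With \eqref{basic} this yields $\|\delta_\sigma\|_4\lea Z^{-1/2}$. Since $|\cN(u,d_\sigma)|\lea|d_\sigma|^2$, the bound on $\cR$ follows from \eqref{B4}.

The right hand side of \eqref{equ} is therefore the sum of a term $\les1$ in $L^\infty\Sigma$ and a term $\lea Z^{-1}$ in the norm $\|\cdot\|_2$. This gives the first part of \eqref{uY}, and $\|\delta_\sigma(t)\|\les|\sigma|^{1/2}$. For the second part, subtract \eqref{equ} from its translate, and note that $\T_\sigma\1_J\ne\1_J$ only on a set of measure at most $2|\sigma|$. To obtain \eqref{uf}, apply \eqref{bil} to the dyadic pieces of $u_{<\nu}$, and \eqref{str} to $u_{\ge\nu}$.
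\end{proof}

We say that $f$ is \emph{fast} if $f=\1_{H\ge Z^2/5}f$. Let $\Pi^K=\1_{\mathrm d(H)<K}\1_{|L|<K}$.

\begin{lemma}\label{cloud}
Let $G=(1-\chi(H/Z^2))F(\psi)$. Then $\|G\|_2\lea Z^{-1/2}$, and
\begin{equation}\label{free}
\|\psi^\sharp(t)-U(t-t')\psi^\sharp(t')\|\lea\min\big(Z^{-1},|t-t'|^{1/2}Z^{-1/2}\big),\qquad|t-t'|\le1 .
\end{equation}
Moreover, for $1\le K\le Z^{3/4}$ and $1\le\nu\le Z$,
\begin{gather}
\|\sw\|_4+K^{1/40}\|(1-\Pi^K)\psi^\sharp\|_4\les Y^{19/20}Z^{-1/2},\label{w4}\\
\|\sw f_{\ge\nu}\|_2\lea Z^{-1/2}\nu^{-c}\|f\|_\Y .\label{wf}
\end{gather}
In particular, \eqref{B4} is improved if $N$ is large.
\end{lemma}

\begin{proof}
Write $F(\psi)=F(u)+F'(u)w+\cN(u,w)$. The first and last terms contribute $\lea Z^{-1}$ to $\|G\|_2$. The middle one contributes $\les\|uw\|_2\lea Z^{-1/2}$. When it is tested against a fast linear solution $f$ of mass one, it gives $\les\|uw\|_2\|uf\|_2\lea Z^{-1}$. This proves \eqref{free}. The difference in \eqref{free} is also $\lea Z^{-1/2}$ in $L^3L^6$, hence $\lea Z^{-5/8}$ in $L^4_{t,x}$ by interpolation. The same holds for $\Pi\psi^\sharp$. On each interval $I$, we may thus replace $\Pi\psi^\sharp$ by a linear solution.

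By \eqref{str}, \eqref{B2} and \eqref{B3}, the modes with $H\ge AZ^2$ or $|L|\ge Z^{3/4}$ contribute $\les YZ^{-9/16}$ in $L^4$. For the remaining modes, $\|\phi_p\|_{L^4}\les Z^{-1/2}$ by Lemma~\ref{hermite}. The Hausdorff--Young inequality in $(t,\vartheta)$ and Minkowski's inequality in $r$ give
\begin{equation}\label{HY}
\Big\|U(t)\sum c_p\phi_p\Big\|_4\les Z^{-1/2}\|c\|_{\ell^{4/3}} .
\end{equation}
A dyadic block $1+\mathrm d(H)\sim K_1$, $1+|L|\sim K_2$ contains $\les K_1K_2$ of these modes. We take a geometric mean of the bounds given by \eqref{B1}, \eqref{B2} and the mass. The coefficients of $\psi^\sharp(t')$ in the block then have $\ell^{4/3}$ norm
\begin{equation}\label{block}
\les(K_1K_2)^{1/4}\big(YK_1^{-1/2}\big)^{11/20}\big(YK_2^{-3/4}\big)^{8/20}=Y^{19/20}K_1^{-1/40}K_2^{-1/20}.
\end{equation}
Summing over the blocks gives \eqref{w4}.

The part of the linear solution in the range of $\Pi^K\1_{H<AZ^2}$ has $\les K^2$ modes, so its norm in $L^4_xL^\infty_t$ is $\les KZ^{-1/2}$. By \eqref{str} and \eqref{smooth},
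\[
\|\sw f_{\ge\nu}\|_2\lea Z^{-1/2}\big(K^{-1/40}+K\nu^{-1/6}\big)\|f\|_\Y,
\]
and we take $K=\nu^{1/7}$. For the cloud factors $w$ and $\delta_\sigma$, use \eqref{conv} and \eqref{uY}.
\end{proof}

\begin{lemma}\label{delta}
If $|\sigma'|\le\sigma$ and $h\le\sigma\le1$, then
\[
\|\su\,\delta_{\sigma'}\|_2\lea\sigma^{3/4},\qquad\|\sw\,\delta_{\sigma'}\|_2\lea Z^{-1/2}\sigma^{1/2+c}.
\]
\end{lemma}

\begin{proof}
By \eqref{equ}, $\delta_{\sigma'}=(U(\sigma')-1)u+r_1+r_2$, with $\|r_1\|_{L^\infty\Sigma}\les\sigma$ and $\|r_2\|_2\lea\sigma/Z$. We multiply $r_1$ using $L^4$ norms, and $r_2$ using the $L^\infty$ bounds on $\su,\sw$. The dyadic piece of $(U(\sigma')-1)u$ at frequency $\nu\le Z$ has $\Y$ norm $\lea\min(\sigma\nu,\nu^{-1})$, where the last piece includes all higher frequencies. We sum with \eqref{uf} and \eqref{wf}.
\end{proof}

The next lemma removes two kinds of non-resonant terms. Fix an even function $\chi_1\in C_c^\infty(-\frac32,\frac32)$ with $0\le\chi_1\le1$ and $\chi_1=1$ on $[-\frac54,\frac54]$.

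\begin{lemma}\label{osc}
Let $f_1,f_2$ be fast, with $\|f_1\|_\Y,\|f_2\|_\Y\le1$, and let $\Lambda\ge Z^2$. Then
\[
\Big|\int_I\!\int\tilde V(u)\bar f_1\bar f_2\Big|+\Big|\int_I\big\langle[\chi_1(H/\Lambda),V(u)]f_1,f_2\big\rangle\Big|\lea Z^{-3/2}.
\]
\end{lemma}

\begin{proof}
Consider the integrals $\int_I\int\tilde V(u)\bar f_1\bar f_2$ and $\int_I\int V(u)f_1\bar f_2$. We claim that they change by $\lea(1+|\sigma|/h)Z^{-3/2}$ when both $f_j$ are replaced by $U(\sigma)f_j$.

Indeed, $U(\sigma)f_j-\T_\sigma f_j=O(|\sigma|)$ in $L^1(I;L^2)$, and translating $I$ by $\sigma$ costs $\les|\sigma|$. After a change of variable, the translation falls on $V(u)$ or $\tilde V(u)$. By Lemma~\ref{core}, this costs
\[
\les\|\delta_\sigma\|_4\|f_1\|_4\|\su f_2\|_2\lea(1+|\sigma|/h)Z^{-3/2}.
\]

The first estimate follows, since $\int k(\sigma)(U(\sigma)f_1)(U(\sigma)f_2)\,d\sigma=0$. Applied to the pair $(f_1,U(-\sigma)f_2)$, the claim bounds $\int_I\langle[U(\sigma),V(u)]f_1,f_2\rangle$. This gives the second estimate, because $\chi_1(H/\Lambda)$ is an average of $U(\sigma)$ at scale $1/\Lambda$.
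\end{proof}

To improve \eqref{B1} and \eqref{B2}, we compare $w$ with its images under symmetries which almost fix the cloud. We call $(g,\omega)$ \emph{admissible} in the following two cases:
\begin{itemize}
\item $g=\T_\sigma$ with $\sigma\in h\mathbb Z$, $0<|\sigma|\le1$, and $\omega=|\sigma|^{1/2}$;
\item $g=e^{i\varphi L}$ with $Z^{-3/4}\le\varphi\le1$, and $\omega=\varphi^{3/4}$.
\end{itemize}
In both cases $\omega\ge Z^{-1}$. In the second one, \eqref{uY} and $|L|\le H$ give $\|(g-1)u\|_\Y\les\varphi^{1/2}$.

\begin{lemma}\label{diff}
Let $(g,\omega)$ be admissible, $f=(g-1)w$ and $f'=(g-1)\psi^\sharp$. Then $\|f'\|_\Y\les Y\omega$ and $\|\su f\|_2\les YZ^{-1/2}\omega$. Moreover, for $d=d_{\sigma'}$, $\sigma'\in\R$ (including $d_0=w$),
\[
\|\su\,(g-1)d\|_2\lea Z^{-1/2}\omega,\qquad\|\sw\,(g-1)d\|_2\lea Z^{-1/2-c}\omega .
\]
\end{lemma}

\begin{proof}
Dyadic summation of \eqref{B1} or \eqref{B2}, together with \eqref{free}, gives $\|f'(t)\|\les Y\omega$. Next, $(i\partial_t-H)f'=(g-1)(\1_JG)$. The jumps of $\1_J$ contribute $\lea\omega Z^{-1/2}$ in $L^1L^2$. The part of $G$ coming from $F(u)$ is $\les Z^{-1}$. Finally,
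\[
|(g-1)(F(\psi)-F(u))|\lea(\su+\sw)|f|+\sw\,|(g-1)u|,
\]
which is $\lea Z^{-1/2}\|f'\|_\Y+Z^{-1/4}\omega$ in the norm $\|\cdot\|_2$. This proves the bound on $f'$. The other bounds follow from \eqref{uf}, \eqref{wf}, \eqref{conv}, and Lemma~\ref{delta} with $\sigma=h$, since $(g-1)d_{\sigma'}=\T_{\sigma'}f+g\delta_{\sigma'}-\delta_{\sigma'}$.
\end{proof}

\begin{lemma}
The bounds \eqref{B1} and \eqref{B2} are improved.
\end{lemma}

\begin{proof}
Keep the notation of Lemma~\ref{diff}, with $\sigma>0$, and put $\sigma=0$ if $g$ is a rotation. Let $\delta=(g-1)u$. On $[0,T-\sigma]$, \eqref{eqw} gives
\begin{align*}
(i\partial_t-H)f={}&V(gu)f+\tilde V(gu)\bar f+\big(F'(gu)-F'(u)\big)w\\
&+(g-1)\big(\cN(u,w)-\cR-\cB\big).
\end{align*}
We estimate the contribution of each term to the variation of $\|f\|^2$ on an interval $I$. The first term gives zero, since $V$ is real. The second gives $\lea Z^{-3/2}\omega^2$, by Lemma~\ref{osc} and \eqref{conv}. The term $\cB$ gives $\lea Z^{-2}\omega$ on the whole of $J$.

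By \eqref{point} and Lemma~\ref{diff}, the terms $\cN$ and $\cR$ give
\[
\lea Z^{-1-c}\omega^2+\int_I\!\int\sw^2|\delta||f| .
\]
For a time translation, the last integral is at most $\|\sw\delta\|_2\|\sw f\|_2\lea Z^{-1-c}\omega^2$. For a rotation, the dyadic pieces of $\delta$ have $\Y$ norm $\lea\min(\varphi\nu,\nu^{-1})$. By \eqref{bil}, the integral is then at most
\[
\|\sw\|_4^2\|\delta f\|_2\lea Z^{-3/2}\varphi^{1/4}\omega\le Z^{-9/8}\omega^2 .
\]

The third term is the main one. We claim that
\begin{equation}\label{mainterm}
\int_I\!\int\su\,|\delta||w||f|\les Y^{39/20}Z^{-1}\omega^2 .
\end{equation}
For a time translation, it suffices by Lemma~\ref{diff} to know that $\|w\delta\|_2\les Y^{19/20}Z^{-1/2}\omega$. This follows from \eqref{uY} and \eqref{w4} if $\sigma\ge1/Z$, and from Lemma~\ref{delta} otherwise.

For a rotation, we may replace $f$ by $f'$. Let $\nu_0=Z^{3/4}$. Since $\|u_{\ge\nu_0}\|_\Y\les Z^{-3/4}$, H\"older's inequality and \eqref{uf} show that the terms where $u_{\ge\nu_0}$ appears, in $\su$ or in $\delta$, satisfy \eqref{mainterm}. For $\delta'=(g-1)u_{<\nu_0}$, \eqref{uY} gives
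\[
\|\delta'\|_4\les\varphi^{1/2},\qquad\||x|^{-1}\delta'\|_4\le\varphi\|\nabla u_{<\nu_0}\|_4\les\varphi .
\]
The operators $x_j$ and $\partial_j$ shift the spectrum of $H$ by $\pm2$, and cost $H^{1/2}$ in the $\Y$ norm. So for $\nu\le\nu_0$, \eqref{bil} gives
\[
\|u_\nu f'\|_2\les\nu^{-1/2}Z^{-1/2}Y\omega,\qquad\||x|u_\nu f'\|_2\les\nu^{1/2}Z^{-1/2}Y\omega .
\]
Hence each dyadic piece of $\su$ contributes
\[
\les\|w\|_4\,Z^{-1/2}Y\omega\,\min\big(\nu^{-1/2}\varphi^{1/2},\nu^{1/2}\varphi\big).
\]
The minimum is at most $\varphi^{3/4}$, and \eqref{mainterm} follows from \eqref{w4}.

Initially $\|f(0)\|\les\omega$, by the smoothness of $a$, \eqref{conv} and \eqref{free}. Summing over $\les Z$ intervals, we get $\|f(t)\|\les Y^{39/40}\omega$ on $[0,T-\sigma]$. Using \eqref{conv} and \eqref{free} again, we find for all $t\in J$ that
\[
\|(U(\sigma)-1)\psi^\sharp(t)\|\les Y^{39/40}\sigma^{1/2},\qquad\|(e^{i\varphi L}-1)\psi^\sharp(t)\|\les Y^{39/40}\varphi^{3/4}.
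\]
For $K\ge10$, average the squares of these bounds over $\sigma\in h\mathbb Z\cap(0,10/K]$ and over $\varphi\in[1/K,5/K]$. The averaged multipliers are at least one on $\{\mathrm d(H)\ge K\}$ and on $\{|L|\ge K\}$, respectively. So \eqref{B1} and \eqref{B2} hold with $A^CY^{39/40}$ in place of $Y$, which is enough if $N$ is large. For $K\le10$, use the mass.
\end{proof}

\begin{lemma}
The bound \eqref{B3} is improved.
\end{lemma}

\begin{proof}
Let $\Lambda\ge Z^2$ and $\psi_<=\1_{H<\Lambda}\psi$. For $4n\le\Lambda$, expand $H^n$ into $4^n$ words of length $2n$ in $x_j,\partial_j$, and apply the Leibniz rule to $F(\psi_<)$. Each letter costs at most $\sqrt{2\Lambda}$ on each of at most five factors. Using \eqref{eigen}, we get $\|H^nF(\psi_<)\|\le\Lambda^3(200\Lambda)^n$. With $n=\lfloor\Lambda/4\rfloor$, this gives
\begin{equation}\label{prod}
\|\1_{H\ge400\Lambda}F(\psi_<)\|\le\Lambda^{-10}.
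\end{equation}

Let $\Lambda_j=800^jZ^2$, $f_j=\1_{H\ge\Lambda_j}\psi$, and $b_j=\sup_t\|f_j(t)\|+\Lambda_j^{-5}$. By \eqref{prod}, $\|f_j\|_\Y\lea b_{j-1}$ for $j\ge1$. With $S=1-\chi_1(H/(400\Lambda_j))$, we have on $J$
\begin{gather*}
\frac d{dt}\langle S\psi,\psi\rangle=2\im\langle F(\psi),Sf_j\rangle,\\
|F(\psi)-F(\psi-f_j)-F'(u)f_j|\lea(\su+\sw)\sw\,|f_j| .
\end{gather*}
We use \eqref{prod} for $F(\psi-f_j)$, Lemma~\ref{osc} for $F'(u)f_j$, and \eqref{uf}, \eqref{wf} for the remainder. The variation of $\langle S\psi,\psi\rangle$ on $I$ is then $\lea Z^{-1-c}b_{j-1}^2$. Its initial value is at most $\Lambda_j^{-20}$. Therefore, uniformly in $j$,
\[
b_{j+1}\le Z^{-c}b_{j-1}+\Lambda_{j+1}^{-5},\qquad\text{hence}\qquad b_j\le AZ^{-c(j-1)/2}+2\Lambda_j^{-5}.
\]
The condition $\Lambda_{j+1}>AZ^2$ forces $j\to\infty$ as $Z\to\infty$. So the sum of $\Lambda_{j+1}b_j$ over these $j$ is at most $Z^{-2}$.
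\end{proof}

All the estimates of this section now hold under the assumptions of Proposition~\ref{avg}.

\section{The averaged dynamics}

We first show that the density of the cloud does not change. Let $\|\zeta\|_*=\sup_t\|\zeta(t)\|_{\Sigma\cap L^\infty}$, and write $V_{\bar z}$ for the derivative of $z\mapsto V(z)$ with respect to $\bar z$.

\begin{lemma}\label{frozen}
For $I\subset J$,
\[
\Big|\int_I\!\int\big(Z|w|^2-\Phi\big)\zeta\Big|+\Big|\int_I\!\int\big(Z\cR-\Phi V_{\bar z}(u)\big)\zeta\Big|\lea Z^{-c}\|\zeta\|_* .
\]
\end{lemma}

\begin{proof}
Let $K_0=Z^{1/100}$. For $|q|\le4K_0$, let $S_q\phi_p=\phi_{p+q}$, with the convention that $\phi_{p+q}=0$ if $p+q\notin\mathbb N^2$. Let $S$ be either $1-\chi_1(H/Z^2)$ or $U(t)S_qU(-t)$. Then $S$ commutes with $i\partial_t-H$, and the functions $S\psi^\sharp$, $S^*\psi^\sharp$ are fast, with $\Y$ norms $\les1$.

We differentiate $\langle Sw,w\rangle$ using \eqref{eqw}, and replace $w$ by $\psi^\sharp$ using \eqref{conv}. On each unit interval, the term $\tilde V$ contributes $\lea Z^{-3/2}$ by Lemma~\ref{osc}. So do $\cN$ and $\cR$, by \eqref{point}, \eqref{uf} and \eqref{w4}. Thus
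\begin{equation}\label{comm}
\langle S\psi^\sharp,\psi^\sharp\rangle\Big|_0^t=-i\int_0^t\big\langle[S,V(u)]\psi^\sharp,\psi^\sharp\big\rangle+O(Y^CZ^{-1/2}).
\end{equation}
With the first choice of $S$, Lemma~\ref{osc} gives $\|\1_{H\ge3Z^2/2}\psi(t)\|\lea Z^{-1/4}$. Set
\[
w^\circ(t)=\1_{|H-Z^2|<K_0}\1_{|L|<K_0}\psi(t)=\sum_pc_p(t)U(t)\phi_p,\qquad\Gamma_q=\sum_pc_{p+q}\bar c_p .
\]
The bound just obtained, \eqref{B1}, \eqref{B2} and Lemma~\ref{cloud} imply
\begin{equation}\label{wcirc}
\|\psi^\sharp-w^\circ\|_\Y\lea K_0^{-1/2},\qquad\|w-w^\circ\|_4\lea Z^{-1/2-c}.
\end{equation}

Now take the second choice of $S$. By \eqref{uf}, replacing $\psi^\sharp$ by $w^\circ$ in \eqref{comm} costs $\lea K_0^{-1/2}$. The matrix elements of $[S_q,V(u)]$ are
\[
\langle V(u)\phi_p,\phi_{p'-q}\rangle-\langle V(u)\phi_{p+q},\phi_{p'}\rangle .
\]
Their leading terms cancel by Lemma~\ref{hermite}, so they are $\les Z^{-1-1/25}$. Since $\sum|c_p|\les K_0$, we conclude that $|\Gamma_q(t)-\Gamma_q(0)|\lea K_0^{-1/2}$ for all $q$. On the other hand, \eqref{block} and Young's inequality $\ell^{4/3}*\ell^{4/3}\subset\ell^2$ give $\|\Gamma\|_{\ell^2(|q|>K)}\lea K^{-1/40}$. Taking $K=K_0^{1/4}$, we obtain
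\begin{equation}\label{Gamma}
\|\Gamma(t)-\Gamma(0)\|_{\ell^2}\lea Z^{-c}.
\end{equation}

Fix $t_0\in I$. By \eqref{wcirc}, \eqref{free} and Lemma~\ref{hermite}, up to an error $\lea Z^{-c}\|\zeta\|_*$,
\[
Z\int_I\!\int|w|^2\zeta=\sum_q\Gamma_q(t_0)\zeta_q,\qquad\zeta_q=\int_Ie^{-2i(q_1+q_2)t}\int\varrho_q\zeta .
\]
Up to bounded factors, the $\zeta_q$ are Fourier coefficients of $\1_I\int_0^\infty\zeta\,dr$ in $(t,\vartheta)$. This function has $L^2$ norm at most $C\|\zeta\|_*$. By \eqref{Gamma}, we may therefore replace $\Gamma(t_0)$ by $\Gamma(0)$. By the definition of $w^0$,
\[
\sum_q\Gamma_q(0)e^{-2i(q_1+q_2)t}\varrho_q=\frac{a^2+O(Z^{-c})}{|x|}.
\]
This proves the first estimate.

For the second one, expand
\[
\cN(u,d)=V_{\bar z}(u)|d|^2+\tfrac12F_{zz}(u)d^2+\tfrac12F_{\bar z\bar z}(u)\bar d^2+O(Y^C|d|^3).
\]
The remainder contributes $\lea Z^{-3/2}\|\zeta\|_4$ to $\int_I\int\cR\zeta$. By \eqref{uY}, \eqref{free} and \eqref{wcirc}, we may replace $d_\sigma$ by $U(\sigma)w^\circ$ with an error $\lea Z^{-1/2-c}$ in $L^4$. It remains to note that
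\[
\int k(\sigma)(U(\sigma)w^\circ)^2d\sigma=0,\qquad\int k(\sigma)|U(\sigma)w^\circ|^2d\sigma=|w^\circ|^2,
\]
and to apply the first estimate to $V_{\bar z}(u)\zeta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{avg}]
By \eqref{conv}, we may work with $u$ instead of $\psi^\flat$. Since $\|\partial_tu(t)\|\lea Z$, the term $\cB$ contributes $\lea Z^{-1}$ to each of the quantities below, and we omit it.

\smallskip\noindent\textbf{Mass and center.} The variations of $M(u)$ and $e^{2it}P(u)$ are obtained by testing $\cR$ against $\mathcal Du$, where $\mathcal D\in\{1,x_j,\partial_j\}$. We claim that in these tests $\cR$ may be replaced by $Z^{-1}\Phi V_{\bar z}(u)$, with an error $\lea Z^{-1-c}$ on each unit interval. To see this, let $\nu$ be a small power of $Z$, and split $u$ into three parts.
\begin{itemize}
\item For $\mathcal Du_{<\nu}$, we apply Lemma~\ref{frozen}.
\item The function $f=\mathcal D(u_{\ge\nu}-u_{\ge Z})$ satisfies $\|f\|_\Y\lea1$ and $f=f_{\ge\nu/2}$. So $\int_I\int|\cR f|\lea\|(\su+\sw)\sw\|_2\|\sw f\|_2\lea Z^{-1}\nu^{-c}$. Also $\int_I\int\Phi|uf|\lea\nu^{-1/6}$ by \eqref{smooth}, since $u/|x|$ is $\les1$ in $L^{4/3}_xL^2_t$.
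\item By \eqref{conv}, $\mathcal Du_{\ge Z}$ is $\lea Z^{-1}$ in $L^2$ and $\lea Z^{-1/2}$ in $L^4$, so it is negligible.
\end{itemize}
Now $V_{\bar z}(u)\bar u$ is real, and $2\re(V_{\bar z}(u)\nabla\bar u)=\nabla(V(u))$. Hence
\begin{equation}\label{MP}
M(u)\Big|_0^t=O(Z^{-c}),\qquad
e^{2it}P(u)\Big|_0^t=\frac iZ\int_0^te^{2it'}\!\int\Phi\nabla\big(V(u)\big)+O(Z^{-c}).
\end{equation}

\smallskip\noindent\textbf{Energy.} We have $\frac d{dt}E(u)=-2\re\langle\cR,\partial_tu\rangle$. Let $D_\sigma=(\T_\sigma-1)/\sigma$. The time frequencies of $u$ lie in $[-Z^2/3,Z^2/3]$. So $\partial_tu=D_h\tilde u$, where $\tilde u=\tilde k*u$ and $\tilde k$ is a Schwartz kernel at scale $h$ with integral one. Let $\sigma_0\in2^{\mathbb N}h$ be comparable to a small negative power of $Z$. We use the identity
\[
D_h=D_{\sigma_0}-\sum_{\sigma\in2^{\mathbb N}h,\ \sigma<\sigma_0}\frac{(\T_\sigma-1)^2}{2\sigma}.
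\]
In the term with index $\sigma$, we move one difference onto $\cR$. The other one gives $y=(\T_\sigma-1)\tilde u$, which is an average of translates of $\delta_\sigma$. The endpoints of $[0,t]$ contribute $\les\sigma^{-1/2}\|\cR\|_2\sup_t\|y\|\lea Z^{-1}$. By \eqref{point} and Lemmas~\ref{delta} and \ref{diff}, each unit interval contributes
\[
\sigma^{-1}\int_I\!\int|(\T_{-\sigma}-1)\cR|\,|y|\lea\sigma^{-1}Z^{-1/2}\sigma^{1/2}\|\sw y\|_2\lea Z^{-1}\sigma^c .
\]
So the whole sum is $O(Z^{-c})$.

In the term $D_{\sigma_0}$, we may replace $\tilde u$ by $u$, since $\|\tilde u-u\|_2\lea Z^{-1}$. We then apply Lemma~\ref{frozen}, and use
\[
2\re\big(V_{\bar z}(u)D_{\sigma_0}\bar u\big)=D_{\sigma_0}\big(V(u)\big)+O\big(A^C|\delta_{\sigma_0}|^2/\sigma_0\big).
\]
The error is acceptable: by Lemmas~\ref{frozen} and \ref{delta}, $\int_I\int\Phi|\delta_{\sigma_0}|^2\lea\sigma_0^{1+c}$, if the power defining $\sigma_0$ is small enough. Moving $D_{\sigma_0}$ onto $\Phi$, we get
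\begin{equation}\label{En}
E(u)\Big|_0^t=\frac1Z\int_0^t\!\int\partial_t\Phi\,V(u)+O(Z^{-c}).
\end{equation}

\smallskip\noindent\textbf{Conclusion.} On $[0,\pi/2]$, the function $u^{(j)}(t,x)=u(t+j\pi/2,(-1)^jx)$ solves \eqref{NLS} up to an error $\lea Z^{-1}$ in $L^1L^2$. By the second assumption in \eqref{hyp}, $u^{(j)}$ and $\Psi_j$ are bounded in $L^2\cap L^{16}$ in terms of $C_0$ only. Strichartz estimates on short intervals then give $\sup_t\|u^{(j)}-\Psi_j\|\lea Z^{-1}$.

This allows us to replace $u^{(j)}$ by $\Psi_j$ in \eqref{MP} and \eqref{En}. Indeed, for both functions, $V$ and $\nabla V$ are $\lea1$ in $L^4_tL^3_x$. So the part of $\Phi$ smoothly localized to $|x|\le Z^{-1/4}$ contributes $\lea Z^{-1/12}$ on each half period. For the other part we integrate by parts, and the difference is $\lea Z^{-1/2}$.

Since $\Phi$ is even in $x$ and $\pi/2$-periodic in $t$, we obtain the formula for $P$. Each half period, including the last incomplete one, contributes $\lea Z^{-1}$ to \eqref{MP} and \eqref{En}. The formula for $\Ei$ follows by expanding $|P(u^0)+Z^{-1}\sum_{j<n}\cF(\Psi_j)|^2$ as a telescoping sum, whose quadratic terms add up to $\lea Z^{-1}$.
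\end{proof}

\section{The force exerted by a narrow beam}

The potential $\Phi$ is singular at the origin. We therefore place the core at a large distance $B$, and aim a narrow beam at it.

Fix $\eta\ge0$ with $\sqrt\eta\in C_c^\infty(0,1)$ and $\int\eta=1$, and let $\eta_B(t)=B\eta(Bt)$. Let $D\ge1$ and $B\ge100D$. Let $\beta\ge0$ satisfy $\sqrt\beta\in C_c^\infty(-D,D)$ and $\|\beta\|_{C^2}\le D$. For $m>0$, define $a\ge0$ by periodicity and
\begin{equation}\label{beam}
a(t,\vartheta)^2=m\,\eta_B(t)\,B\beta(B\vartheta),\qquad0\le t\le\frac\pi2,\quad|\vartheta|\le\frac\pi2 .
\end{equation}
Then $\|w^0\|^2\le4mD^2$.

\begin{lemma}\label{force}
Let $v$ solve \eqref{NLS}, with $P(v)=0$ and $\sup_t\|v(t)\|_\Sigma\le C_1$. Let $\Psi=\tau_{e^{-2it}z}v$, where $z=Be_1+z'$ and $|z'|\le D$. Set $b=\re z'_2$. Then
\[
\cF(\Psi)=-im\,e_2\iint\eta_B(t)\beta'(y_2+b)V(v)\,dy\,dt+O(mD^3B^{-1/3}).
\]
In the cubic case,
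\[
\cW(\Psi)=-4m\iint\eta_B(t)\beta'(y_2+b)\im(\bar v\,\partial_2v)\,dy\,dt+O(mD^3B^{-1/3}).
\]
The implicit constants depend only on $C_1$. In both cases, $|\cF(\Psi)|+|\cW(\Psi)|\le C(C_1,B)\,m$.
\end{lemma}

\begin{proof}
By Strichartz estimates, on $[0,\pi/2]$, $v$ is bounded in $L^r_tL^\infty_x$ for all finite $r$, and $F(v)$ is bounded in $L^1\Sigma$. In any orthonormal coordinates, $U(t)$ is a product of one-dimensional flows. The one-dimensional Strichartz estimate thus bounds $\langle y\rangle v$ and $\nabla v$ in $L^4_tL^\infty_{y_2}L^2_{y_1}$. Consequently, for any moving line $\ell(t)$ of fixed direction,
\begin{equation}\label{line}
\Big\|\int_{\ell(t)}\big(\langle y\rangle^2|V(v)|+\langle y\rangle|\nabla(V(v))|\big)\Big\|_{L^{3/2}_t}\le C .
\end{equation}
Integration against $\Phi$ is a superposition of integrals over lines through the origin, with total weight $m\eta_B(t)\int\beta\le2mD^2\eta_B(t)$. This proves the last statement.

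Write $e^{-2it}z=x(t)+i\xi(t)$, so that $\dot x=2\xi$ and
\[
\cW(\Psi)=\iint\Big(\partial_t\Phi\,V(\Psi)-2\Phi\,\xi(t)\cdot\nabla\big(V(\Psi)\big)\Big).
\]
For $0\le t\le1/B$ we have $x(t)=Be_1+\re z'+O(D/B)$ and $|\xi(t)|\le CD$. Let $\theta$ be a cutoff at scale $B$, equal to one for $|x-Be_1|\le B/4$ and supported in $|x-Be_1|\le B/2$.

On the support of $1-\theta$, the variable $y=x-x(t)$ satisfies $|y|\ge B/8$. We have $\|\eta_B\|_{L^3}\le CB^{2/3}$ and $\|\eta_B'\|_{L^3}\le CB^{5/3}$. By \eqref{line}, $(1-\theta)\Phi$ therefore contributes $O(mD^3B^{-1/3})$ to $\cF$ and to $\cW$.

The function $\Phi_1(t,y)=(\theta\Phi)(t,y+x(t))$ is smooth. Expanding $B\vartheta$ and $B/r$ at $Be_1$, we find
\[
\nabla\Phi_1=m\eta_B(t)\Big(\beta'(y_2+b)e_2+O\big(D^3\langle y\rangle/B\big)\Big).
\]
An integration by parts gives the formula for $\cF$. The contribution of $\Phi_1$ to $\cW$ is $\iint\partial_t\Phi_1V(v)$. In the cubic case, $V(v)=2|v|^2$ and $\partial_t|v|^2=-2\,{\rm div}\im(\bar v\nabla v)$. So this contribution equals $-4\iint\nabla\Phi_1\cdot\im(\bar v\nabla v)$, which gives the formula for $\cW$.
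\end{proof}

\section{Proof of Theorems~\ref{main} and \ref{main2}}

We take $s_0=\alpha/1000$ and $\gamma=\alpha/2500$. In both proofs, we apply Proposition~\ref{avg} to the beam \eqref{beam} and to $u^0=\tau_{Be_1}v^0$, where $v^0\in\mathcal S\setminus\{0\}$ is fixed. We set
\[
z'(t)=\frac{e^{2it}P(\psi^\flat(t))}{M(\psi^\flat(t))}-Be_1,\qquad\tilde\psi(t)=\tau_{-e^{-2it}Be_1}\psi(t).
\]
Then $\tilde\psi$ is a Schwartz solution of \eqref{NLS}, and for $B\le Z$,
\begin{equation}\label{close}
\|\tilde\psi(0)-v^0\|_{\Sigma^{s_0}}\le CZ^{s_0}\|w^0\| .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $\beta_0\ge0$ with $\sqrt{\beta_0}\in C_c^\infty(-1,1)$, $\|\beta_0\|_{C^2}\le1$, and $\beta_0'=-c_0<0$ on $[-\frac12,\frac12]$. Choose
\[
R=Z^{\alpha/552},\quad D=R^2,\quad B=D^{12},\quad m=D^{-3},\quad T=ZR/m,
\]
and $\beta(y)=D\beta_0(y/D)$. Then $A=B^{23}$ and $\|w^0\|\le2/R$. The assumptions on the data in Proposition~\ref{avg} hold for large $Z$, and the right hand side of \eqref{close} tends to zero. We claim that on $[0,T]$,
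\begin{equation}\label{claim}
\Ei(\psi^\flat(t))\le\Ei(v^0)+1,\qquad\Big|z'(t)-z'(0)-\frac{4ic_0R}\pi\frac tTe_2\Big|\le1 .
\end{equation}

As long as \eqref{claim} holds, so does \eqref{hyp}. Lemma~\ref{force} then applies to each $\Psi_j$, with $C_1$ and $|b|$ bounded in terms of $v^0$. We have $|\beta'|\le1$, and $\beta'(y_2+b)=-c_0$ for $|y|\le D/4$. Also $\int\im(\bar v\,\partial_2v)=0$. Therefore
\[
\cF(\Psi_j)=2ic_0mM(\Psi_j)e_2+O(m/D),\qquad\cW(\Psi_j)=O(m/D).
\]
By Proposition~\ref{avg}, \eqref{claim} holds with $O(1/R)+o(1)$ in place of $1$. The claim follows by continuity.

Since $\|\psi^\sharp\|\to0$ as $Z\to\infty$, we have shown that, uniformly on $[0,T]$,
\[
\tilde\psi(t)=\tau_{z(t)}v(t)+o_{L^2}(1),\qquad z(t)=\frac{4c_0R}\pi\frac tT(\sin2t+i\cos2t)e_2,
\]
where $\|v(t)\|_\Sigma$ is bounded in terms of $v^0$. The proportion of times $t\in[0,T]$ at which $|\re z(t)|$ or $|\im z(t)|$ is less than $2\sqrt R$ tends to zero. At all other times, $\mathcal M(\sqrt R,\tilde\psi(t))=o(1)$. As $T^\gamma\le\sqrt R$,
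\[
\frac1T\int_0^T\mathcal M(T^\gamma,\tilde\psi(t))\,dt\longrightarrow0\qquad\text{as }Z\to\infty .
\]

Let $\mathcal O_n$ be the set of nonzero data in $\Sigma^s$ for which this average is less than $1/n$ for some $T>n$. It is open, by the continuity of the flow in $L^2$. It is dense, because $v^0$ was arbitrary. Every datum in $\bigcap_n\mathcal O_n$ satisfies $(1^o)$, along some sequence $T_n\to\infty$. We obtain $(2^o)$ by choosing suitable times $t_n\in[T_n/2,T_n]$. Then $(3^o)$ follows from the conservation of mass, after discarding finitely many terms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
We may assume that $\G_\lambda$ is not empty. Since $\lambda>-2$, every $Q\in\G_\lambda$ satisfies $c\|Q\|_\Sigma^2+\|Q\|_{L^6}^6\le\mu\|Q\|_{L^4}^4$. This bounds $\|Q\|_\Sigma$ from below. It also bounds it from above, because for any $\rho>0$,
\[
\mu\|Q\|_{L^4}^4\le\tfrac12\|Q\|_{L^6}^6+C\|Q\|^2,\qquad\|Q\|^2\le\rho^{-2}\|xQ\|^2+C_\rho\|Q\|_{L^6}^2 .
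\]
By elliptic regularity and the maximum principle, $\G_\lambda$ is compact in $\Sigma$ and contained in $\mathcal S$.

By monotonicity, $|Q(y)|\le C/|y|$ on $\G_\lambda$. So there is $y_0$ such that, for all $Q\in\G_\lambda$, the function $V(Q)=-2\mu|Q|^2+3|Q|^4$ is negative and radially non-decreasing on $|y|\ge y_0$, and tends to zero. Fix a nonzero profile $\beta$ supported in $[y_0,y_0+1]$, and fix $D$ accordingly. By compactness,
\begin{equation}\label{pos}
-\int\beta'(y_2)V(Q)=\int\beta(y_2)\,\partial_2\big(V(Q)\big)\ge3c_1>0,\qquad Q\in\G_\lambda .
\end{equation}

Let $v^0\in\G_\lambda$ and $m=A^{-1/2}$, and let $B$ be a large constant. The right hand side of \eqref{close} tends to zero as $Z\to\infty$. We combine Proposition~\ref{avg} with the last statement of Lemma~\ref{force}. By continuity, there is $c_2=c_2(B)>0$ such that
\[
\Ei(\psi^\flat(t))\le\Ei(v^0)+1,\qquad|z'(t)|\le1,\qquad0\le t\le T:=c_2Z/m .
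\]

Suppose that $\tilde\psi(t)$ stays within $L^2$ distance $\varepsilon_0$ of $\G_\lambda$ on $[0,T]$. For large $Z$, the function $\tau_{-e^{-2it}Be_1}\psi^\flat(t)$ is then within distance $2\varepsilon_0$ of $\G_\lambda$. It is bounded in $\Sigma$, independently of $B$. Since $P=0$ on $\G_\lambda$, and
\[
|P(f)-P(g)|\le C\|f-g\|\,(\|f\|_\Sigma+\|g\|_\Sigma),
\]
we get $|z'(t)|\le C\varepsilon_0$.

It follows that, for $0\le t\le1/B$, the function $v(t)$ associated with $\Psi_j$ in Lemma~\ref{force} is within distance $C(\varepsilon_0+B^{-1/2})$ of $\G_\lambda$. The map $V:L^2\to L^1$ is uniformly continuous on bounded subsets of $\Sigma$. So if $B$ is large and $\varepsilon_0$ is small, \eqref{pos} and Lemma~\ref{force} give
\[
\im\cF(\Psi_j)\cdot e_2\ge c_1m\qquad\text{for all }j<\lfloor 2T/\pi\rfloor .
\]
Fix such a $B$. By Proposition~\ref{avg}, $|z'(T)|\ge c_3$ for large $Z$, where $c_3>0$ does not depend on $\varepsilon_0$ or $v^0$. This is a contradiction if $C\varepsilon_0<c_3$.
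\end{proof}

\appendix

\section{Proof of Lemma~\ref{hermite}}\label{app}

Let $L_n$ be the Laguerre polynomials. The operator $e^{i\xi\cdot x}$ is a product of two displacement operators, one for each of the commuting oscillators $a_\pm^*$. The classical formula for their diagonal matrix elements gives
\[
\int e^{i\xi\cdot x}|\phi_p|^2dx=L_{p_1}(y)L_{p_2}(y)e^{-y},\qquad y=|\xi|^2/4 .
\]
Assertion $(1^o)$ follows from Plancherel's theorem, the Cauchy--Schwarz inequality, and the bound
\[
\int_0^\infty L_n(y)^4e^{-2y}dy\le C\,\frac{\log(2+n)}{1+n};
\]
see \cite[Section~1.5]{Than}.

For $(2^o)$, let $\rho=Z^{1/10}$ and $\ell=p_1-p_2$. Write $\phi_p=(Zr)^{-1/2}y_p(r)e^{i\ell\vartheta}$, with $y_p$ real. If $H\phi_p=\Lambda\phi_p$, then
\[
y_p''+Z^2y_p=\epsilon_py_p,\qquad\epsilon_p=r^2+\frac{\ell^2-1/4}{r^2}+Z^2-\Lambda,\qquad\int_{1/\rho}^\rho|\epsilon_p|\,dr\le C\rho^3 .
\]
The amplitude $b_p=(y_p-iy_p'/Z)e^{-iZr}$ satisfies $|b_p'|\le|\epsilon_p||b_p|/Z$. So it is constant on $[1/\rho,\rho]$, up to a relative error $O(Z^{-7/10})$.

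Since $\phi_{p_*}=\pm\pi^{-1/2}L_{n_*}(r^2)e^{-r^2/2}$, Fej\'er's formula \cite[Theorem~8.22.1]{Sz} on $1\le r\le2$ gives $b_{p_*}=\pm\frac{\sqrt2}\pi e^{-i\pi/4}+O(Z^{-7/10})$. Suppose that $p^+$ is obtained from $p$ by raising one index. The formula for $a_\pm^*$ gives $y_{p^+}=-y_p'/Z+O(\rho|b_p|/Z)$ on $[1,2]$. Hence $b_{p^+}=-ib_p(1+O(Z^{-7/10}))$. After at most $2\rho$ steps, we obtain on $[1/\rho,\rho]$
\[
y_p(r)=\pm\frac{\sqrt2}\pi\cos\Big(Zr-\frac\pi4-\frac\pi2(p_1+p_2-2n_*)\Big)+O(Z^{-3/5}),
\]
with a sign independent of $p$.

On this annulus, $Z\phi_p\bar\phi_{p'}-\varrho_{p-p'}$ is therefore the sum of $O(Z^{-3/5}/r)$ and of terms $r^{-1}e^{\pm2iZr}$ times bounded functions of $\vartheta$. After an integration by parts in $r$, its integral against $\zeta$ is $O(Z^{-1/2}\|\zeta\|_\Sigma)$. Outside the annulus, both $\|\zeta\|_{L^2}$ and $\int|\zeta|/|x|$ are $O(\rho^{-1/2}\|\zeta\|_\Sigma)$. We conclude with $(1^o)$, which gives $Z\|\phi_p\phi_{p'}\|_{L^2}\le C\log Z$.

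\end{document}
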